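\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\du}{\delta\! u}
\newcommand{\dr}{\delta\!\rho}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\begin{document}

\begin{center}
{\large\bf Incompressible flows with bounded density:\\ the optimal range of critical spaces}

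\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the incompressible Navier--Stokes equations in $\R^3$ with a density that is only assumed to lie between two arbitrary positive constants. We prove global existence and uniqueness for initial velocities that are small in $\dot B^{3/p-1}_{p,\infty}$, whenever
$$p\le p_*:=\frac{12}{6-\sqrt2}=2.6168\ldots,$$
and in fact in a larger Besov--Morrey space. A local result holds for large data. For such densities the range previously known was $p\le2$. We also show that $p_*$ is the exact threshold for the accompanying estimate. For every $p>p_*$ there is a smooth density, bounded above and below, for which $\sup_t\sqrt t\,\|u(t)\|_{L_\infty}$ is not bounded by a multiple of the critical norm of small data. In particular, Kato's $L_3$ estimate does not extend to fluids with general bounded density. Both results come from the large-scale behaviour of the Stokes resolvent, which obeys a Darcy law with complex permeability.
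\end{abstract}

\noindent{\it MSC:} 35Q30, 76D05, 35B27

\noindent{\it Key words:} Inhomogeneous Navier--Stokes equations, bounded density, large jumps, critical regularity, Morrey spaces, Darcy's law.

\section*{Introduction}

A mixture of immiscible incompressible fluids with a common viscosity, normalized here to $1$, is governed by the \emph{inhomogeneous Navier--Stokes system}
\begin{equation}\label{NS}
\begin{array}{lcl}
\rho_t+\dv(\rho u)=0&\mbox{in}&\R^3\times(0,T),\\
(\rho u)_t+\dv(\rho u\otimes u)-\Delta u+\nabla P=0&\mbox{in}&\R^3\times(0,T),\\
\dv u=0&\mbox{in}&\R^3\times(0,T),\\
\rho|_{t=0}=\rho_0,\qquad u|_{t=0}=u_0&\mbox{in}&\R^3,
\end{array}
\end{equation}
for the density $\rho$, the velocity $u$ and the pressure $P$. To allow any geometry of the phases and jumps of any size, we ask only that $\rho_0$ be measurable and satisfy
\begin{equation}\label{rho}
0<m\le\rho_0\le M<\infty .
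\end{equation}
Our purpose is to find out how much of the theory of homogeneous fluids in scaling invariant spaces survives under this hypothesis.

Finite energy weak solutions have long been available, see \cite{Lions}. Unique solutions under \eqref{rho} alone were constructed by Danchin and Mucha \cite{DM}, locally in time and for $u_0\in W^2_2$. Their global results require $M/m$ to be close to $1$. That restriction was removed, and the regularity of $u_0$ lowered, in \cite{PZZ,CZZ}, and vacuum was included in \cite{DM2}. Critical regularity was reached by Zhang \cite{Z} for $u_0$ small in $\dot B^{1/2}_{2,1}$, with uniqueness due to Danchin and Wang \cite{DW}. Hao, Shao, Wei and Zhang \cite{HSWZ} then treated $\dot H^{1/2}$. The best result known to us is that of Hao, Shao, Wei, Zhang and Zhang \cite{HSWZZ}, where $u_0$ is small in $\dot B^{1/2}_{2,\infty}$.

All these spaces are built on $L_2$, because the energy method is insensitive to the roughness of $\rho$. For constant density one can go much further, to $L_3$ \cite{Kato} and to $\dot B^{3/p-1}_{p,\infty}$ for all finite $p$. For \eqref{NS}, the results with $p>2$ that we know of assume either that $\rho_0$ is close to a constant \cite{DW,HSWZZ} or that it has some regularity \cite{AGZ,HNSWZZ}.

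We settle the matter as follows, with $p_*=12/(6-\sqrt2)$.
\begin{itemize}
\item For every density satisfying \eqref{rho} and every $p\le p_*$, small data in $\dot B^{3/p-1}_{p,\infty}$ generate unique global solutions, and $\sqrt t\,\|u(t)\|_{L_\infty}$ is bounded by a multiple of the norm of $u_0$.
\item For every $p>p_*$ this bound is false for a suitable density, even with an arbitrarily small power of the norm of $u_0$ on the right-hand side.
\end{itemize}

The statements are given in Section \ref{s:main}. Section \ref{s:linear} contains the resolvent estimates on which everything rests, and Section \ref{s:moving} adapts them to a density that moves with the flow. Uniqueness, existence and optimality are proved in Sections \ref{s:uniq}, \ref{s:exist} and \ref{s:opt}. Two approximation lemmas are proved in the Appendix.

\section{Main results}\label{s:main}

We begin with notation. Throughout the paper,
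$$\gamma:=\frac1{\sqrt2},\qquad s:=\frac{1-\gamma}2=0.1464\ldots,\qquad p_*=\frac3{1+s}\cdotp$$
Outside Section \ref{s:opt}, constants $C$ depend only on $m$ and $M$. We write $\|\cdot\|_\infty$ for the norm of $L_\infty(\R^3)$, $B_R$ for the ball $B(0,R)$ and $\PP$ for the Leray projector. We set $\dv(b\otimes w)=\partial_j(b_jw)$ and $\dot u=u_t+u\cdot\nabla u$. The dot product on $\C^3$ is bilinear.

Our basic space is the Morrey space $\cM$, with norm
$$\|f\|_\cM:=\sup_{x\in\R^3,\ r>0}r^{-\gamma/2}\|f\|_{L_2(B(x,r))}.$$
It contains $L_{p_*}$, and $\|f(\cdot/\ell)\|_\cM=\ell^{1+s}\|f\|_\cM$. Convolutions with $L_1$ kernels are bounded on $\cM$, and so are Calder\'on--Zygmund operators such as $\PP$, see \cite{CF}. For $\tau>0$ we put
$$\|w\|_{(\tau)}:=\|w\|_\cM+\tau^{\frac12}\|\nabla w\|_\cM+\tau^{\frac{1+s}2}\|w\|_\infty .$$

Let $\cX$ be the space of tempered distributions $a$ such that $e^{t\Delta}a\to0$ in $\mathcal S'$ as $t\to\infty$ and
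$$\|a\|_\cX:=\sup_{t>0}\ t^{\frac{1-s}2}\|\nabla e^{t\Delta}a\|_\cM<\infty .$$
This is one of the critical Besov--Morrey spaces of Kozono and Yamazaki \cite{KY}. Replacing $\cM$ by $L_{p_*}$ gives the norm of $\dot B^s_{p_*,\infty}$. Hence
\begin{equation}\label{emb}
\dot B^{3/p-1}_{p,\infty}\hookrightarrow\dot B^{s}_{p_*,\infty}\hookrightarrow\cX\qquad\mbox{for }1\le p\le p_* .
\end{equation}

A \emph{solution} on $[0,T)$ is a pair $(\rho,u)$ that satisfies \eqref{NS} in the sense of distributions for some $P$, with $m\le\rho\le M$, $\rho$ weak-$*$ continuous in time, and $u\in C([0,T);L_{2,loc})$. We measure it by
\begin{align*}
\Xi^0_u(T)&:=\sup_{0<t<T}\Bigl(t^{\frac12}\|u(t)\|_\infty+t^{-\frac s2}\|u(t)-u_0\|_\cM+t^{\frac{1-s}2}\|\nabla u(t)\|_\cM\Bigr),\\
\Xi_u(T)&:=\Xi^0_u(T)+\operatorname*{ess\,sup}_{0<t<T}\Bigl(t\|\nabla u(t)\|_\infty+t^{1-\frac s2}\|\dot u(t)\|_{(t)}\Bigr).
\end{align*}
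Both quantities are scaling invariant. In the uniqueness statement, only one of the two solutions needs the higher regularity.

\begin{theo}\label{th:uniq}
There is $c_1=c_1(m,M)\in(0,1/4]$ with the following property. Let $0<T\le\infty$, and let $(\rho^1,u^1)$, $(\rho^2,u^2)$ be solutions on $[0,T)$ with the same initial data. If
$$\Xi^0_{u^1}(T)<\infty,\qquad\sup_{0<t<T}t^{\frac12}\|u^1(t)\|_\infty\le c_1,\qquad\Xi_{u^2}(T)\le c_1,$$
then $\rho^1=\rho^2$ and $u^1=u^2$.
\end{theo}

The next theorem is our main result. It covers both global existence for small data and local existence for large data.

\begin{theo}\label{th:exist}
Let $0<m\le M$. There are positive constants $c_2$ and $C$, depending only on $m$ and $M$ and satisfying $Cc_2\le c_1$, such that the following holds for every $\rho_0$ obeying \eqref{rho}.
\begin{itemize}
\item[(i)] If $\dv u_0=0$ and $\|u_0\|_\cX\le c_2$, then \eqref{NS} has a global solution with
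\begin{equation}\label{main}
\Xi_u(\infty)\le C\|u_0\|_\cX .
\end{equation}
\item[(ii)] Let $u_0=a_1+a_2$ with divergence-free $a_1\in\cX$ and $a_2\in W^1_2$. If $T>0$ is such that $\ep:=\|a_1\|_\cX+T^{1/4}\|\nabla a_2\|_{L_2}\le c_2$, then \eqref{NS} has a solution on $[0,T)$ with $\Xi_u(T)\le C\ep$.
\end{itemize}
In both cases the solution is unique in the sense of Theorem \ref{th:uniq}.
\end{theo}

\begin{rem}
By \eqref{emb}, part (i) applies to small data in $\dot B^{3/p-1}_{p,\infty}$ for all $p\le p_*$. By density, part (ii) applies to all data in $\dot B^{3/p-1}_{p,r}$ with $p\le p_*$ and $r<\infty$. The number of derivatives required of $u_0$, which is $2$ in \cite{DM} and $1/2$ in \cite{HSWZZ}, drops to $s$. For example, let $\varphi\in C_c^\infty\setminus\{0\}$ and $s<a<1/2$. As $N\to\infty$, the fields $N^{-1-a}\curl(\varphi(x)\sin(Nx_3)e_1)$ tend to zero in $\cX$ and to infinity in $\dot B^{1/2}_{2,\infty}$. On the other hand, we treat neither bounded domains, as \cite{DM} does, nor vacuum, as \cite{HSWZZ} does.
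\end{rem}

In particular one may take $\rho_0=m+(M-m)1_{A_0}$, with any measurable set $A_0$ and any ratio $M/m$. The density then keeps this form, and the set occupied by the heavy fluid at time $t$ is the image of $A_0$ under a measure preserving homeomorphism of $\R^3$ (Remark \ref{r:flow}).

Our last theorem shows that the exponent $p_*$ belongs to the problem and not to the method.

\begin{theo}\label{th:opt}
Let $p>p_*$ and $0<\alpha\le1$. There exist a smooth density $\rho_0$, bounded away from zero and bounded together with all its derivatives, and divergence-free fields $u_0^j\in C_c^\infty(\R^3)$, with the following properties. For every $k\ge0$, the sequence $u_0^j$ tends to zero in $\cX\cap W^k_p$, and the global solutions given by Theorem \ref{th:exist} satisfy
$$\frac{\sup_{t>0}\sqrt t\,\|u^j(t)\|_\infty}{\|u_0^j\|_{W^k_p}^{\alpha}}\longrightarrow\infty .$$
\end{theo}

\begin{rem}
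For $p_*<p<3$, the space $W^1_p$ embeds in $L_3$ and in $\dot B^{3/q-1}_{q,1}$ for all $q\ge p$. Hence, whatever $r\in[1,\infty]$, the small data estimate
$$\sup_{t>0}\sqrt t\,\|u(t)\|_\infty\le C(\rho_0)\,\|u_0\|_{\dot B^{3/p-1}_{p,r}}$$
holds for all densities bounded above and away from zero if and only if $p\le p_*$. It also fails with the norm of $L_3$. Theorem \ref{th:opt} does not assert nonexistence or nonuniqueness, and the contrast $M/m$ of the density constructed depends on $p$ and $\alpha$.
\end{rem}

Let us explain where $p_*$ comes from, and which ideas are borrowed. Consider the system $\lambda\rho w-\Delta w+\nabla P=0$, $\dv w=0$, with $\re\lambda\ge0$. At distances much larger than $|\lambda|^{-1/2}$ it behaves like a Darcy law $w=-K\nabla P$, a phenomenon familiar from porous media \cite{Mik}. Since inertia and viscosity compete, the permeability $K$ is complex, and its numerical range lies in a sector of half-opening $\pi/4$. Our exponent is $\gamma=\cos(\pi/4)$.

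To exploit this for a density without any structure, we argue by compactness in the manner of Avellaneda and Lin \cite{AL}; Shen \cite{Shen} did so for periodic porous media. In the limit we use the test functions of the theory of $p$-ellipticity \cite{CM,CD}, in a finite Moser iteration as in \cite{DP}. The time dependence of $\rho$ is handled by differentiating the resolvent, following Kato and Tanabe \cite{KT}. Higher regularity comes from differentiating the equation along the flow, as in \cite{Hoff,DM}. For uniqueness we estimate the difference of the densities in a space of order $-1$ without having $\nabla u\in L_1(L_\infty)$, as is done in \cite{HSWZ,HSWZZ}. Finally, Theorem \ref{th:opt} starts from a singular solution of a complex elliptic equation, of the kind found in \cite{MNP,Frehse}. Its coefficients are approximated by the permeability of a bundle of disjoint periodic pipes, arranged like the Mikado flows of \cite{DS}.

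\section{Linear estimates for a fixed density}\label{s:linear}

In this section $\rho$ is a time independent measurable function with $m\le\rho\le M$. We study
\begin{equation}\label{res}
\lambda\rho w-\Delta w+\nabla P=f+\dv F,\qquad\dv w=0,
\end{equation}
where $P$ may be any distribution. Let $\cV$ be the space of divergence-free fields $w$ with $w,\nabla w\in\cM$. For $b\in L_\infty$ and $h,\nabla h\in\cM$, we define $h\dv b:=\dv(b\otimes h)-b\cdot\nabla h$. This is the usual product when $\dv b$ is bounded.

\begin{theo}\label{th:res}
There is $\delta=\delta(m,M)>0$ such that, for $\lambda\ne0$ with $|\arg\lambda|\le\pi/2+\delta$ and for $f,F\in\cM$, System \eqref{res} has a unique solution $w=:\cR_\lambda(f+\dv F)$ in $\cV$. With $\tau=1/|\lambda|$,
\begin{align}
\|\cR_\lambda f\|_{(\tau)}&\le C\tau\|f\|_\cM,\label{Ra}\\
\|\cR_\lambda\dv F\|_\cM+\tau^{\frac12}\|\nabla\cR_\lambda\dv F\|_\cM&\le C\tau^{\frac12}\|F\|_\cM,\label{Rb}\\
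\|\cR_\lambda(h\dv b)\|_{(\tau)}&\le C\tau^{\frac12}\|b\|_\infty\bigl(\|h\|_\cM+\tau^{\frac12}\|\nabla h\|_\cM\bigr),\label{Rc}\\
\|\cR_\lambda(fg)\|_\cM&\le C\tau^{\frac{1-s}2}\|f\|_\cM\|g\|_\cM\qquad\mbox{if }f,g,fg\in\cM.\label{Rd}
\end{align}
If $f,F\in\cM\cap L_2$, then $w$ is the variational solution in $W^1_2$. If the data are bounded in $\cM$ and converge weakly in $L_{2,loc}$, then the solutions converge weakly in $L_{2,loc}$.
\end{theo}

The proof relies on the following decay property at large scales.

\begin{lem}\label{l:decay}
There are $\delta,\theta\in(0,1/4)$ and $R_0\ge1$, depending only on $m$ and $M$, with the following property. Let $|\lambda|=1$, $|\arg\lambda|\le\pi/2+\delta$ and $R\ge R_0$. If $w\in W^1_2(B_R)$ solves \eqref{res} in $B_R$ with zero right-hand side, then
$$\|w\|_{W^1_2(B_{\theta R})}\le\tfrac12\,\theta^{\gamma/2}\|w\|_{W^1_2(B_R)}.$$
\end{lem}

\begin{proof}
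\emph{Step 1: choice of $\delta$.} Consider the function
$$H(\vartheta,x)=(1-x)\cos\Bigl(\frac\vartheta2-\eta\Bigr)+x\cos\Bigl(\frac\vartheta2+\eta\Bigr)-k\Bigl(1-\frac m{2M}\,x^2\sin^2\vartheta\Bigr).$$
For $\eta=0$ and $k=\gamma$, it is nonnegative on $[0,\pi/2]\times[0,1]$. It vanishes there only at $(\pi/2,0)$, and at that point $\partial_\eta H>0$. So $H$ is positive on this rectangle for $k=\gamma$ and some small $\eta>0$, which we fix. By continuity, we can then fix $\delta\in(0,1/4)$, $k\in(\gamma,8/9)$ and $c>0$ such that
\begin{equation}\label{H}
H\ge c\quad\mbox{on }[0,\pi/2+\delta]\times[0,1].
\end{equation}

\emph{Step 2: blow-down.} Let $\theta\in(0,1/4)$, and suppose that no $R_0$ works for this $\theta$. We rescale counterexamples with radii $1/\ell_j\to\infty$ to the unit ball, normalize them, and conjugate them if necessary. We obtain solutions of
\begin{equation}\label{blow}
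\lambda_j\rho_jw_j-\ell_j^2\Delta w_j+\nabla P_j=0,\qquad\dv w_j=0\qquad\mbox{in }B_1,
\end{equation}
with $m\le\rho_j\le M$, $\im\lambda_j\ge0$, $\int_{B_1}P_j=0$ and
\begin{equation}\label{norm}
\int_{B_1}\bigl(|w_j|^2+\ell_j^2|\nabla w_j|^2\bigr)=1,\qquad\int_{B_\theta}\bigl(|w_j|^2+\ell_j^2|\nabla w_j|^2\bigr)>\frac{\theta^\gamma}4\cdotp
\end{equation}
Along a subsequence, $\lambda_j\to\lambda=e^{i\vartheta}$ with $0\le\vartheta\le\pi/2+\delta$, and $w_j\rightharpoonup U$, $\rho_jw_j\rightharpoonup G$ in $L_2(B_1)$. Note that $\dv U=0$. We may also assume that, as measures on $B_1$,
$$\rho_j|w_j|^2\rightharpoonup\mu_1,\qquad\ell_j^2|\nabla w_j|^2\rightharpoonup\mu_2,\qquad\rho_jw_j\cdot w_j\rightharpoonup\nu_1,\qquad\ell_j^2\nabla w_j:\nabla w_j\rightharpoonup\nu_2 .$$
Clearly $|\nu_1|\le\mu_1$ and $|\nu_2|\le\mu_2$. Put $\mu=\mu_1+\mu_2$.

By \eqref{blow} and \eqref{norm}, $\nabla P_j\to-\lambda G$ strongly in $W^{-1}_2(B_1)$. Ne\v cas' inequality, $\|\pi\|_{L_2(B_1)}\le C\|\nabla\pi\|_{W^{-1}_2(B_1)}$ for $\pi$ of mean zero, shows that $P_j\to P$ \emph{strongly} in $L_2(B_1)$. Moreover $\nabla P=-\lambda G$, so $\|P\|_{W^1_2(B_1)}\le C$.

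Test \eqref{blow} by $\varphi\bar w_j$ and by $\varphi w_j$, where $\varphi\in C_c^\infty(B_1)$. The viscous terms containing $\nabla\varphi$ are $O(\ell_j)$. The pressure terms $\int P_j\bar w_j\cdot\nabla\varphi$ and $\int P_jw_j\cdot\nabla\varphi$ pass to the limit. We get
\begin{equation}\label{divcurl}
\lambda\mu_1+\mu_2=-\nabla P\cdot\bar U,\qquad\lambda\nu_1+\nu_2=-\nabla P\cdot U .
\end{equation}
Since $\re\bigl(e^{-i\vartheta/2}(\lambda\mu_1+\mu_2)\bigr)=\cos(\vartheta/2)\,\mu$, all four measures are integrable functions.

\emph{Step 3: a pointwise inequality.} For $\zeta\in\C$ with $|\zeta|=1$, the sequence $\rho_j|\re(\zeta w_j)|^2$ converges to $\frac12(\mu_1+\re(\zeta^2\nu_1))$. We apply weak lower semicontinuity for a countable dense set of $\zeta$. It follows that, almost everywhere and for all such $\zeta$,
$$\max\Bigl(m|\re(\zeta U)|^2,\ M^{-1}|\re(\zeta G)|^2\Bigr)\le\tfrac12\bigl(\mu_1+\re(\zeta^2\nu_1)\bigr).$$
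Adding the inequalities for $\zeta=1$ and $\zeta=i$ gives
\begin{equation}\label{lsc}
|U|^2+|\nabla P|^2\le C\mu .
\end{equation}
At a given point, choose $\zeta$ with $\zeta^2\nu_1=|\nu_1|$, and use the inequality for $\zeta$ and $i\zeta$. Then
$$|\im(G\cdot\bar U)|\le|\im(\zeta G)|\,|\re(\zeta U)|+|\re(\zeta G)|\,|\im(\zeta U)|\le\sqrt{M/m}\,\sqrt{\mu_1^2-|\nu_1|^2}.$$
By \eqref{divcurl}, $G\cdot\bar U=\mu_1+\bar\lambda\mu_2$, so the left-hand side equals $\mu_2\sin\vartheta$. Hence $\mu_2^2\sin^2\vartheta\le\frac{2M}m\,\mu\,(\mu_1-|\nu_1|)$. Writing $\mu_2=x\mu$ with $x\in[0,1]$, we deduce that
$$|\nabla P\cdot U|\le|\nu_1|+\mu_2\le\Bigl(1-\frac m{2M}\,x^2\sin^2\vartheta\Bigr)\mu .$$
Set $\psi=\vartheta/2+\eta$. The last inequality, \eqref{divcurl} and \eqref{H} give
\begin{equation}\label{pell}
-\re\bigl(e^{-i\psi}\,\nabla P\cdot\bar U\bigr)-k\,|\nabla P\cdot U|\ \ge\ H(\vartheta,x)\,\mu\ \ge\ c\,\mu\qquad\mbox{a.e. in }B_1 .
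\end{equation}

\emph{Step 4: Moser iteration.} Let $q=2/(1-k)$, so that $6<q<18$. For $r\in[2,q]$ and $N>0$ put $h=\min(|P|,N)^{r-2}$. On the set $\{0<|P|<N\}$,
$$\nabla(hP)=\frac r2\,h\,\nabla P+\frac{r-2}2\,h\,\frac{P^2}{|P|^2}\,\nabla\bar P ,$$
and almost everywhere outside it, $\nabla(hP)=h\nabla P$. Since $(r-2)/r\le k$, inequality \eqref{pell} yields
$$-\re\bigl(e^{-i\psi}\,\nabla(hP)\cdot\bar U\bigr)\ge c\,h\mu .$$
For real $\varphi\in C_c^\infty(B_1)$ we have $\int\nabla(\varphi^2hP)\cdot\bar U=0$. Therefore $c\int\varphi^2h\mu\le2\int|\varphi||\nabla\varphi|\,h|P||U|$, and by \eqref{lsc},
$$\int\varphi^2h\mu\le C\int|\nabla\varphi|^2h|P|^2 .$$
Also $|\nabla(h^{1/2}|P|)|^2\le Ch\mu$. We apply Sobolev's inequality and let $N\to\infty$ to get
$$\int\varphi^2|P|^{r-2}\mu+\bigl\|\varphi|P|^{r/2}\bigr\|_{L_6}^2\le C\int|\nabla\varphi|^2|P|^r,\qquad2\le r\le q.$$
We know that $P$ is bounded in $L_6(B_1)$. The choice $r=6$ bounds it in $L_{18}(B_{3/4})$, and then $r=q$ bounds it in $L_{3q}(B_{1/2})$. Finally, $r=2$ and H\"older's inequality give
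$$\int_{B_\theta}\mu\le C\theta^{-2}\int_{B_{2\theta}}|P|^2\le C_0\,\theta^{1-2/q}=C_0\,\theta^k,$$
where $C_0$ depends only on $m$ and $M$. But \eqref{norm} implies $\int_{B_\theta}\mu\ge\min(m,1)\,\theta^\gamma/4$. Since $k>\gamma$, this is a contradiction if $\theta$ is small enough in terms of $m$ and $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:res}]
The bounds on $\rho$ are invariant under translations and dilations, so we may assume $|\lambda|=1$. After multiplication by $e^{-i(\arg\lambda)/2}$, the form associated with \eqref{res} is coercive on divergence-free fields of $W^1_2$. So for $f,F\in L_2$ there is a variational solution, and
\begin{equation}\label{LM}
\|w\|_{W^1_2}\le C\bigl(\|f\|_{L_2}+\|F\|_{L_2}\bigr).
\end{equation}

\emph{Large balls.} Let $D=\|f\|_\cM+\|F\|_\cM$, and let $w$ be a solution in $\cV$ or in $W^1_2$. Put
$$E(R)=\sup_x\|w\|_{W^1_2(B(x,R))},\qquad A=\sup_{R\ge\theta R_0}R^{-\gamma/2}E(R)<\infty .$$
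Given a ball of radius $R\ge R_0$, let $w'$ be the variational solution whose data are $f$ and $F$ restricted to this ball. Then $\|w'\|_{W^1_2}\le CDR^{\gamma/2}$, and Lemma \ref{l:decay} applies to $w-w'$. Thus
$$E(\theta R)\le\tfrac12\theta^{\gamma/2}E(R)+CDR^{\gamma/2}.$$
This gives $A\le A/2+CD$, so $A\le CD$. In particular, uniqueness holds in $\cV$.

\emph{Small balls.} Let now $f,F\in\cM\cap L_2$, and let $w$ be the variational solution. By the previous step and Sobolev's embedding, $\|w\|_{L_6(B(x,\theta R_0))}\le CD$. So $\|w\|_{L_2(B(x,r))}\le CDr$ for $r\le\theta R_0$, and hence $\|w\|_\cM\le CD$. Next, write
\begin{equation}\label{repr}
w=(1-\Delta)^{-1}\PP\bigl(f+(1-\lambda\rho)w+\dv F\bigr).
\end{equation}
The boundedness of Calder\'on--Zygmund operators gives $\|\nabla w\|_\cM\le CD$.

Let $Y=e^{-|x|}/(4\pi|x|)$. The kernel of $(1-\Delta)^{-1}\PP$ is $\cK=Y\,{\rm Id}+\nabla^2\bigl((4\pi|x|)^{-1}-Y\bigr)$, so that
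\begin{equation}\label{kernel}
|\cK(x)|\le C|x|^{-1}(1+|x|)^{-2},\qquad|\nabla\cK(x)|\le C|x|^{-2}(1+|x|)^{-2}.
\end{equation}
On the unit ball, $\cK\in L_2$ and $\nabla\cK\in L_{6/5}$. The annulus of radius $2^n$, $n\ge0$, contributes at most $CD2^{n(\gamma-3)/2}$ to the convolution \eqref{repr}. Hence
$$\|w\|_\infty\le CD+C\sup_x\|F\|_{L_6(B(x,1))}.$$

For general $f,F\in\cM$, we restrict the data to $B_n$ and let $n\to\infty$. A weak limit is a solution with the same bounds. Likewise, weak compactness and uniqueness give the last assertion of the theorem. We have proved \eqref{Ra} and \eqref{Rb}. Inequality \eqref{Rc} follows too, because $\|h\|_{L_6(B(x,1))}\le C(\|h\|_\cM+\|\nabla h\|_\cM)$.

To prove \eqref{Rd}, we may again assume that $fg\in L_2$. Put $w_1=\PP(Y*(fg))$. Then $\cR_\lambda(fg)=w_1+\cR_\lambda((1-\lambda\rho)w_1)$, so it suffices to bound $Y*(fg)$ in $\cM$. By the Cauchy--Schwarz inequality,
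$$|Y*(fg)|^2\le\bigl(e^{-|x|}*|g|^2\bigr)\bigl((e^{-|x|}|x|^{-2})*|f|^2\bigr).$$
The first factor is at most $C\|g\|_\cM^2$. The integral of the second over a ball of radius $r$ is at most $Cr^\gamma\|f\|_\cM^2$.
\end{proof}

We now pass to the time variable. For $\tau>0$, let $\Gamma_\tau$ be the boundary of $\{|\lambda|>1/\tau,\ |\arg\lambda|<(\pi+\delta)/2\}$, oriented upwards. For a holomorphic family $h_\lambda$ of polynomial growth, set
$$\cI_\tau(h_\lambda)=\frac1{2\pi i}\int_{\Gamma_\tau}e^{\lambda\tau}h_\lambda\,d\lambda .$$
The radius of the arc is immaterial, and $\cI_\tau(1)=0$, $\cI_\tau(1/\lambda)=1$. On $\Gamma_\tau$ we have $\|\cdot\|_{(\tau)}\le(\tau|\lambda|)^{(1+s)/2}\|\cdot\|_{(1/|\lambda|)}$. Therefore, for $0\le a\le2$,
\begin{equation}\label{contour}
\|h_\lambda\|_{(1/|\lambda|)}\le|\lambda|^{-a}\ \mbox{ for all }\lambda\quad\Longrightarrow\quad\|\cI_\tau(h_\lambda)\|_{(\tau)}\le C\tau^{a-1},
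\end{equation}
and the same holds with the norm of $\cM$ on both sides.

By uniqueness, $\cR_\lambda-\cR_{\lambda'}=(\lambda'-\lambda)\cR_\lambda\rho\cR_{\lambda'}$, so $\cR_\lambda$ is holomorphic. Put $S(\tau)=\cI_\tau(\cR_\lambda)$. An integration by parts shows that also $S(\tau)=\tau^{-1}\cI_\tau(\cR_\lambda\rho\cR_\lambda)$. Using the latter formula for $\dv F$, we obtain from Theorem \ref{th:res}
\begin{equation}\label{S}
\begin{gathered}
\|S(\tau)f\|_{(\tau)}\le C\|f\|_\cM,\qquad\|S(\tau)\dv F\|_{(\tau)}\le C\tau^{-\frac12}\|F\|_\cM,\\
\|S(\tau)(fg)\|_\cM\le C\tau^{-\frac{1+s}2}\|f\|_\cM\|g\|_\cM .
\end{gathered}
\end{equation}
Note that $\cR_\lambda$ and $S(\tau)$ vanish on gradients.

\section{The transported density}\label{s:moving}

When $\rho$ depends on time, we write $\cR^\sigma_\lambda$ and $S^\sigma(\tau)$ for the operators associated with $\rho(\sigma)$. A transported density need not be continuous in time with values in $L_\infty$. Thanks to \eqref{Rc}, its resolvent is nevertheless Lipschitz in time. This leads to the following estimates.

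\begin{prop}\label{p:duh}
Let $I=[t_0,t]$ with $0\le t_0<t$. Let $v$ be bounded on $\R^3\times I$, and let $\rho$ be weak-$*$ continuous on $I$ with $m\le\rho\le M$. Let $w\in C(I;L_{2,loc})$, and assume that $w$, $\nabla w$ and $g$ are bounded in $\cM$ on $I$. If
$$\rho_t+\dv(\rho v)=0,\qquad(\rho w)_t+\dv(\rho v\otimes w)-\Delta w+\nabla\pi=g,\qquad\dv w=0,$$
then
\begin{align}
\bigl\|w(t)-S^{t_0}(t-t_0)(\rho w)(t_0)\bigr\|_{(t)}&\le C\int_{t_0}^t\Bigl(\frac t{t-\sigma}\Bigr)^{\frac{1+s}2}\bigl(\|g\|_\cM+\|v\|_\infty\|\nabla w\|_\cM\bigr)\,d\sigma,\label{D1}\\
\|w(t)\|_\cM\le C\|w(t_0)\|_\cM&+\int_{t_0}^t\Bigl(\|S^\sigma(t-\sigma)g\|_\cM+C\,\frac{\|v\|_\infty\|w\|_\cM}{(t-\sigma)^{1/2}}\Bigr)d\sigma .\label{D2}
\end{align}
\end{prop}

\begin{proof}
Put $y_\lambda(\sigma)=\cR^\sigma_\lambda(\rho w)(\sigma)$. By uniqueness in $\cV$,
\begin{equation}\label{y}
\lambda y_\lambda-w=\cR^\sigma_\lambda\Delta w .
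\end{equation}
For $\sigma'<\sigma$, subtracting the equations for $y_\lambda(\sigma)$ and $y_\lambda(\sigma')$ gives
$$y_\lambda(\sigma)-y_\lambda(\sigma')=\cR^\sigma_\lambda\biggl[\int_{\sigma'}^\sigma\bigl(\Delta w-\dv(\rho v\otimes w)+g\bigr)+\lambda y_\lambda(\sigma')\dv\int_{\sigma'}^\sigma\rho v\biggr].$$
By Theorem \ref{th:res}, $y_\lambda$ is Lipschitz from $I$ to $\cV$, with a constant that grows polynomially in $|\lambda|$. Let $\sigma$ be a Lebesgue point of $\nabla w$, $\rho v$, $\rho v\otimes w$ and $g$, viewed as functions with values in $L_{2,loc}$. Divide by $\sigma-\sigma'$ and let $\sigma'\uparrow\sigma$. The weak continuity of $\cR_\lambda^\sigma$ and \eqref{y} yield
\begin{equation}\label{yprime}
\partial_\sigma y_\lambda=\lambda y_\lambda-w+\cR^\sigma_\lambda g+n_\lambda,
\end{equation}
where
$$n_\lambda=\cR^\sigma_\lambda\bigl[\lambda y_\lambda\dv(\rho v)-\dv(\rho v\otimes w)\bigr]=\cR^\sigma_\lambda\bigl[(\cR^\sigma_\lambda\Delta w)\dv(\rho v)-\rho v\cdot\nabla w\bigr].$$
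Applying \eqref{Ra}--\eqref{Rc} to the first and to the second expression, respectively, we find
\begin{equation}\label{n}
\|n_\lambda\|_\cM\le C|\lambda|^{-\frac12}\|v\|_\infty\|w\|_\cM,\qquad\|n_\lambda\|_{(1/|\lambda|)}\le C|\lambda|^{-1}\|v\|_\infty\|\nabla w\|_\cM .
\end{equation}
Let $h>0$. Multiply \eqref{yprime} by $e^{\lambda(t+h-\sigma)}$, and integrate over $I$ and over a fixed contour. Since $\cI_\tau(1)=0$, the term $-w$ drops out:
$$S^t(h)(\rho w)(t)=S^{t_0}(t+h-t_0)(\rho w)(t_0)+\int_{t_0}^t\Bigl(S^\sigma(t+h-\sigma)g+\cI_{t+h-\sigma}(n_\lambda)\Bigr)d\sigma .$$
By \eqref{y}, \eqref{Rb} and \eqref{contour}, the left-hand side is $w(t)+O(h^{1/2})$ in $\cM$. We let $h\to0$, by dominated convergence. Inequalities \eqref{D1} and \eqref{D2} then follow from \eqref{contour}, \eqref{S}, \eqref{n} and $\|\cdot\|_{(t)}\le(t/\tau)^{(1+s)/2}\|\cdot\|_{(\tau)}$ for $\tau\le t$.
\end{proof}

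We also need the Lagrangian flow of a solution with $\Xi_u(T)\le1/4$. For $0<\sigma\le t<T$, let $X_{t,\sigma}(x)$ be the position at time $t$ of the particle that is at $x$ at time $\sigma$. The map $X_{t,\sigma}$ preserves the measure, and
\begin{equation}\label{flow}
\|DX_{t,\sigma}\|_\infty,\ \|DX_{t,\sigma}^{-1}\|_\infty\le(t/\sigma)^{1/4},\qquad\|X_{t,\sigma}-{\rm Id}\|_\infty\le\sqrt t .
\end{equation}

\begin{rem}\label{r:flow}
For $\sigma'<\sigma$ we have $X_{t,\sigma'}=X_{t,\sigma}\circ X_{\sigma,\sigma'}$. So $\|X_{t,\sigma'}-X_{t,\sigma}\|_\infty\le(t\sigma)^{1/4}$, and the inverses differ by at most $\sqrt\sigma$. Hence $X_{t,\sigma}$ converges uniformly, as $\sigma\to0$, to a measure preserving homeomorphism $X_{t,0}$. Letting $\sigma\to0$ in the identity $\int\rho(t)\varphi=\int\rho(\sigma)\,\varphi\circ X_{t,\sigma}$ shows that $\rho(t)\circ X_{t,0}=\rho_0$.
\end{rem}

\section{Proof of Theorem \ref{th:uniq} -- uniqueness}\label{s:uniq}

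Put $\du=u^1-u^2$ and $\dr=\rho^1-\rho^2$. Since the initial velocities agree,
$$D:=\sup_{0<t<T}t^{-s/2}\|\du(t)\|_\cM<\infty .$$

We first write $\dr$ as a divergence. It satisfies
$$\dr_t+\dv(\dr\,u^2)=-\dv(\rho^1\du).$$
Let $X$ be the flow of $u^2$. Fix $t$ and $\varphi\in C_c^\infty(\R^3)$. The function $\varphi_\sigma=\varphi\circ X_{t,\sigma}$ is Lipschitz and compactly supported on $\R^3\times[t_0,t]$ for $t_0>0$, and it is transported by $u^2$. Hence
$$\int\dr(t)\varphi\,dx=\int\dr(t_0)\varphi_{t_0}\,dx+\int_{t_0}^t\!\int\rho^1\du\cdot\nabla\varphi_\sigma\,dx\,d\sigma .$$
Now $\dr(t_0)=-\dv\int_0^{t_0}(\rho^1u^1-\rho^2u^2)$. By \eqref{flow}, the first term on the right is therefore at most $C\sqrt{t_0}\,(t/t_0)^{1/4}\|\nabla\varphi\|_{L_1}$, which tends to zero with $t_0$. It follows that
$$\dr(t)=\dv b(t),\qquad b(t)=-\int_0^t\bigl(DX_{t,\sigma}\,(\rho^1\du)(\sigma)\bigr)\circ X_{t,\sigma}^{-1}\,d\sigma .$$
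The field $b(t)$ is bounded, because $\|\du(\sigma)\|_\infty\le\sigma^{-1/2}$. The preimage under $X_{t,\sigma}$ of a ball of radius $r$ lies in a ball of radius $(t/\sigma)^{1/4}r$. So
\begin{equation}\label{b}
\|b(t)\|_\cM\le M\int_0^t(t/\sigma)^{1/2}\|\du(\sigma)\|_\cM\,d\sigma\le CD\,t^{1+s/2}.
\end{equation}

We turn to the velocity. For positive times, $u^2$ is locally Lipschitz in $(x,t)$. Hence $\rho^2\dot u^2=\Delta u^2-\nabla P^2$ and
$$(\rho^1u^2)_t+\dv(\rho^1u^1\otimes u^2)=\rho^1\dot u^2+\rho^1\du\cdot\nabla u^2 ,$$
where $\dot u^2=u^2_t+u^2\cdot\nabla u^2$. Subtracting this from the equation for $u^1$, we get
$$(\rho^1\du)_t+\dv(\rho^1u^1\otimes\du)-\Delta\du+\nabla\pi=g:=-\dr\,\dot u^2-\rho^1\du\cdot\nabla u^2 .$$
Proposition \ref{p:duh} applies on $[t_0,t]$ for every $t_0>0$, with $\rho=\rho^1$ and $v=u^1$. We have $\dr\,\dot u^2=\dv(b\otimes\dot u^2)-b\cdot\nabla\dot u^2$. So \eqref{S} and \eqref{b} give, for almost every $\sigma$,
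\begin{align*}
\|S^\sigma(\tau)g(\sigma)\|_\cM&\le C\Bigl(\tau^{-\frac12}\|b\|_\cM\|\dot u^2\|_\infty+\tau^{-\frac{1+s}2}\|b\|_\cM\|\nabla\dot u^2\|_\cM+\|\du\|_\cM\|\nabla u^2\|_\infty\Bigr)\\
&\le Cc_1D\Bigl(\tau^{-\frac12}\sigma^{\frac{s-1}2}+\tau^{-\frac{1+s}2}\sigma^{s-\frac12}+\sigma^{\frac s2-1}\Bigr).
\end{align*}
With $\tau=t-\sigma$, each of the three terms in the last bracket has integral $Ct^{s/2}$ over $(0,t)$. The last term of \eqref{D2} is bounded like the first of them, and $\|\du(t_0)\|_\cM\to0$ as $t_0\to0$. Thus $D\le Cc_1D$. For $c_1$ small enough we conclude that $\du=0$, and then $\dr=0$ by \eqref{b}. \qed

\section{Proof of Theorem \ref{th:exist} -- existence}\label{s:exist}

We treat (i) as the case $a_2=0$, $T=\infty$, $\ep=\|u_0\|_\cX$ of (ii). The data enter the estimates through
$$N_t(a):=t^{-\frac s2}\|a-e^{t\Delta}a\|_\cM+t^{\frac{1-s}2}\|\nabla e^{t\Delta}a\|_\cM+t^{1-\frac s2}\|\Delta e^{t\Delta}a\|_\cM+t^{\frac12}\|e^{t\Delta}a\|_\infty .$$
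The heat kernel satisfies $\|e^{t\Delta}f\|_{(t)}\le C\|f\|_\cM$. So for $\|a\|_\cX=1$ we have $\|\Delta e^{t\Delta}a\|_\cM\le Ct^{s/2-1}$ and $\|\Delta e^{t\Delta}a\|_\infty\le Ct^{-3/2}$. Integrating the first bound from $0$ and the second from $\infty$ gives the first of the inequalities
\begin{equation}\label{N}
N_t(a)\le C\|a\|_\cX,\qquad N_t(a)\le Ct^{1/4}\|\nabla a\|_{L_2}\quad(a\in W^1_2).
\end{equation}
The second follows in the same way from the $L_2$--$L_{p_*}$ and $L_6$--$L_\infty$ bounds for $e^{t\Delta}$.

\subsection{A priori estimates}

Let $W^\infty_2=\bigcap_kW^k_2$. Consider a solution on $[0,T']$ with $m\le\rho\le M$, such that $\rho-m$, $u$ and $\nabla P$ are smooth in time with values in $W^\infty_2$. Write $\Xi=\Xi_u(T')$, $\Xi^0=\Xi_u^0(T')$ and $N=\sup_{t<T'}N_t(u_0)$. We claim that
\begin{equation}\label{boot}
\Xi\le1\quad\Longrightarrow\quad\Xi\le CN+C\,\Xi^2 .
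\end{equation}

\emph{The velocity.} Fix $t$ and let $h=e^{t\Delta}u_0$. Since $\cR^0_\lambda(\rho_0h)=\lambda^{-1}(h+\cR^0_\lambda\Delta h)$,
$$S^0(t)(\rho_0u_0)-h=S^0(t)\bigl(\rho_0(u_0-h)\bigr)+\cI_t\bigl(\lambda^{-1}\cR^0_\lambda\Delta h\bigr).$$
The norm $\|\cdot\|_{(t)}$ of this field is at most $C(\|u_0-h\|_\cM+t\|\Delta h\|_\cM)\le CNt^{s/2}$. Moreover
\begin{equation}\label{conv}
\|u(\sigma)\|_\infty\|\nabla u(\sigma)\|_\cM\le\Xi^2\sigma^{s/2-1}.
\end{equation}
So \eqref{D1}, with $t_0=0$, $v=w=u$ and $g=0$, gives $\|u(t)-h\|_{(t)}\le C(N+\Xi^2)t^{s/2}$. Therefore
\begin{equation}\label{X0}
\Xi^0\le CN+C\,\Xi^2 .
\end{equation}

\emph{The gradient part of $\dot u$.} Write $\dot u=z+\xi$, where
$$z=\PP\dot u,\qquad\xi=({\rm Id}-\PP)(u\cdot\nabla u)=\nabla\Delta^{-1}(\partial_iu_k\,\partial_ku_i).$$
Then $\|\xi\|_\cM\le C\|u\|_\infty\|\nabla u\|_\cM$ and $\|\nabla\xi\|_\cM\le C\|\nabla u\|_\infty\|\nabla u\|_\cM$. Also $|\xi|\le C|x|^{-2}*|\nabla u|^2$. Splitting this convolution at $|x|=\sqrt t$ gives
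$$\|\xi\|_\infty\le C\bigl(t^{\frac12}\|\nabla u\|_\infty^2+t^{\frac\gamma2-1}\|\nabla u\|_\cM^2\bigr)\le C\,\Xi^2t^{-\frac32}.$$
Altogether,
\begin{equation}\label{xi}
\|\xi(t)\|_{(t)}\le C\,\Xi^2t^{s/2-1}.
\end{equation}

\emph{The solenoidal part of $\dot u$.} Apply $\partial_t+u\cdot\nabla$ to the equation $\rho\dot u-\Delta u+\nabla P=0$. This operator annihilates $\rho$, and $\Delta\xi$ is a gradient. So
$$(\rho z)_t+\dv(\rho u\otimes z)-\Delta z+\nabla\pi=g,$$
with
$$g=-\Delta u\cdot\nabla u-2\,\partial_ku\cdot\nabla\partial_ku+\partial_kP\,\nabla u_k-\rho\,(\xi_t+u\cdot\nabla\xi).$$
From $\Delta u=\PP(\rho\dot u)$ we get $\|\nabla^2u\|_\cM+\|\nabla P\|_\cM\le C\|\dot u\|_\cM$. By the symmetry of the last expression for $\xi$, we have $\xi_t=2({\rm Id}-\PP)(u_t\cdot\nabla u)$, where $u_t=\dot u-u\cdot\nabla u$. Using \eqref{conv} and $\Xi\le1$, we find at time $\sigma$
$$\|g\|_\cM\le C\|\nabla u\|_\infty\bigl(\|\dot u\|_\cM+\|u\|_\infty\|\nabla u\|_\cM\bigr)\le C\,\Xi^2\sigma^{s/2-2}.$$
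The product $\|u\|_\infty\|\nabla z\|_\cM$ obeys the same bound.

We apply \eqref{D1} to $z$ on $[t/2,t]$. Since $\rho z=\Delta u-\rho\xi-\nabla P$, the initial term is controlled by lower order norms. Indeed, by \eqref{S},
$$\bigl\|S^{t/2}(t/2)(\rho z)(t/2)\bigr\|_{(t)}\le C\bigl(t^{-\frac12}\|\nabla u(t/2)\|_\cM+\|\xi(t/2)\|_\cM\bigr).$$
Together with \eqref{xi}, this gives
\begin{equation}\label{udot}
t^{1-s/2}\|\dot u(t)\|_{(t)}\le C\,\Xi^0+C\,\Xi^2 .
\end{equation}

\emph{The Lipschitz norm.} We have $u=(1-t\Delta)^{-1}\PP(u-t\rho\dot u)$, and $\nabla\cK\in L_1$ by \eqref{kernel}. Hence
$$t\|\nabla u(t)\|_\infty\le C\bigl(t^{\frac12}\|u(t)\|_\infty+t^{\frac32}\|\dot u(t)\|_\infty\bigr).$$
With \eqref{X0} and \eqref{udot}, this proves \eqref{boot}.

For a smooth solution, $t\mapsto\Xi_u(t)$ is continuous and tends to zero with $t$. So if $N$ is below a constant depending only on $m$ and $M$, a continuity argument yields
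\begin{equation}\label{apriori}
\Xi_u(T')\le CN .
\end{equation}

\subsection{Construction of the solution}

We use the classical theory for smooth data, see \cite{D} and \cite[Section 5.2]{DM}. If \eqref{rho} holds, $\dv u_0=0$ and $\rho_0-m,\,u_0\in W^\infty_2$, then there is a maximal solution on some interval $[0,T^*)$ with the regularity assumed above. If $T^*$ is finite, then $\nabla u\notin L_\infty(0,T^*;L_2)\cap L_1(0,T^*;L_\infty)$.

Choose $\rho_0^j\in m+C_c^\infty$ satisfying \eqref{rho} and converging to $\rho_0$ almost everywhere. Let $a_1^j$ be the approximations of $a_1$ given by Lemma \ref{l:approx} in the Appendix, and put $u_0^j=a_1^j+e^{\Delta/j}a_2$. Then $u_0^j\to u_0$ in $L_{2,loc}$, and $\sup_{t<T}N_t(u_0^j)\le C\ep$ by \eqref{N}.

If $c_2$ is small, \eqref{apriori} applies to the corresponding solutions $(\rho^j,u^j)$ up to time $\min(T,T_j^*)$. It bounds $u^j$ and $\nabla u^j$ away from $t=0$. Testing the momentum equation by $u^j_t$ gives
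$$\frac d{dt}\|\nabla u^j\|_{L_2}^2\le M\|u^j\|_\infty^2\|\nabla u^j\|_{L_2}^2 .$$
By the continuation criterion, $T_j^*\ge T$. Thus $\Xi_{u^j}(T)\le C\ep$.

In particular $u^j$, $\nabla u^j$ and $u_t^j$ are uniformly bounded on compact subsets of $\R^3\times(0,T)$. Moreover $\rho^j_t=-\dv(\rho^ju^j)$, with $\|\rho^ju^j\|_\infty\le Ct^{-1/2}$. By the Arzel\`a--Ascoli theorem, along a subsequence, $u^j\to u$ locally uniformly in $\R^3\times(0,T)$, and $\rho^j(t)\to\rho(t)$ weak-$*$, locally uniformly in $t\in[0,T)$.

This suffices to pass to the limit in \eqref{NS}, and in $\dot u^j=u^j_t+\dv(u^j\otimes u^j)$. By lower semicontinuity, $\Xi_u(T)\le C\ep$. This includes the bound $\|u(t)-u_0\|_\cM\le C\ep t^{s/2}$, so $u$ is continuous at $t=0$ and takes the initial value $u_0$. After decreasing $c_2$ so that $Cc_2\le c_1$, uniqueness follows from Theorem \ref{th:uniq}. \qed

\section{Proof of Theorem \ref{th:opt} -- optimality}\label{s:opt}

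Since $p>p_*$, we have $s+1-3/p>0$. So the open interval
$$J=\bigl\{\beta\in(0,s):\ 2(s-\beta)<\alpha\,(\beta+1-3/p)\bigr\}$$
is not empty. We shall build a density whose Darcy law has a solution with pressure of size $|x|^{-\beta}$, for some $\beta\in J$. A velocity of size $R^{-1-\beta}$ placed at distance $R$ will then produce a response of size one near the origin. In this section, constants may depend on all the objects constructed, but not on $R$.

\subsection{A singular solution of Darcy's law}

Fix $\beta_0\in J$ and put $\kappa=\sqrt{\beta_0(1-\beta_0)}$. For a small $\epsilon_0>0$, define
$$P_0=\frac{x_1+ix_2}{|x|^{1+\beta_0}},\qquad Z_\pm=x\pm\kappa\,e_3\times x,\qquad K_\pm=\frac{Z_\pm\otimes Z_\pm}{|x|^2}+\epsilon_0\,{\rm Id}.$$
The matrices $K_\pm$ are real, positive definite, and depend only on $\omega=x/|x|$. We have
$$Z_\pm\cdot\nabla P_0=(-\beta_0\pm i\kappa)P_0,\qquad\dv Z_\pm=3,\qquad\Delta P_0=-(2+\kappa^2)|x|^{-2}P_0 .$$
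Hence $\dv(K_\pm\nabla P_0)=-d_\pm|x|^{-2}P_0$, where
\begin{align*}
d_\pm&=-(-\beta_0\pm i\kappa)(1-\beta_0\pm i\kappa)+\epsilon_0(2+\kappa^2)\\
&=\kappa\bigl(2\kappa\mp i(1-2\beta_0)\bigr)+\epsilon_0(2+\kappa^2).
\end{align*}
Now $(2\kappa)^2+(1-2\beta_0)^2=1$, and the condition $\beta_0<s$ means exactly that $1-2\beta_0>\sin(\pi/4)$. So we can fix $\epsilon_0$ such that $d_\pm=|d_+|e^{\mp i\phi}$ with $\pi/4<\phi<\pi/2$. Set
$$\lambda=-e^{2i\phi},\qquad K_0=K_++\lambda^{-1}K_- .$$
Then $\re\lambda>0$, and
$$\dv(K_0\nabla P_0)=0\quad\mbox{in }\R^3\setminus\{0\},\qquad\re(K_0\xi\cdot\bar\xi)\ge\epsilon_0|\xi|^2\quad(\xi\in\C^3).$$

\begin{lem}\label{l:stable}
There is $\eta\in(0,\epsilon_0/2)$ with the following property. For every smooth matrix field $K$ on $S^2$ with $\sup|K-K_0|\le\eta$, the equation $\dv(K(\omega)\nabla P)=0$ has a nonzero smooth solution $P=|x|^\zeta Y(\omega)$ in $\R^3\setminus\{0\}$ with $-\re\zeta\in J$.
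\end{lem}

\begin{proof}
Define $\cL_K(\zeta):W^1_2(S^2)\to W^{-1}_2(S^2)$ by $-\dv(K\nabla(|x|^\zeta Y))=|x|^{\zeta-2}\cL_K(\zeta)Y$. Explicitly,
$$\langle\cL_K(\zeta)Y,Y'\rangle=\int_{S^2}K\bigl(\zeta Y\omega+\nabla_SY\bigr)\cdot\bigl(-(\zeta+1)Y'\omega+\nabla_SY'\bigr).$$
This operator is linear in $K$ and polynomial in $\zeta$. Let $|K-K_0|\le\epsilon_0/2$. Taking $Y'=\bar Y$ shows that $\cL_K(-1/2)$ is coercive, hence invertible. Each $\cL_K(\zeta)$ differs from it by a compact operator.

By the analytic Fredholm theorem, $\cL_{K_0}(\zeta)$ is invertible outside a discrete set. Choose a closed disc $D$ centred at $-\beta_0$, contained in $\{-\re\zeta\in J\}$, and whose boundary avoids this set. For all small $\eta$ we have $\|\cL_K(\zeta)^{-1}\|\le C$ on $\partial D$, with $C$ independent of $\eta$.

If $\cL_K$ were invertible throughout $D$, the maximum principle would give $\|\cL_K(-\beta_0)^{-1}\|\le C$. This is impossible for small $\eta$, because $\cL_K(-\beta_0)$ maps $P_0|_{S^2}$ to an element of norm $O(\eta)$. So $\cL_K(\zeta)$ has a nontrivial kernel for some $\zeta\in D$. Its elements are smooth by elliptic regularity.
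\end{proof}

\subsection{The density and the data}

Let $\langle\cdot\rangle$ denote the mean over $\T^3=\R^3/\mathbb Z^3$. For a bounded function $\varrho\ge1$ on $\T^3$ and $\xi\in\C^3$, consider the cell problem
\begin{equation}\label{cell}
\lambda\varrho V_\xi-\Delta_yV_\xi+\nabla_y\pi_\xi=\xi,\qquad\dv_yV_\xi=0\qquad\mbox{in }\T^3 .
\end{equation}
Its permeability is the matrix defined by $K[\varrho]\xi=\langle V_\xi\rangle$. Lemma \ref{l:pipes} in the Appendix provides $h>0$ and a smooth function $\varrho\ge1$ on $S^2\times\T^3$ such that $K(\omega):=K[\varrho(\omega,\cdot)]$ satisfies
\begin{equation}\label{real}
|h^{-1}K(\omega)-K_0(\omega)|\le\eta,\qquad\langle\varrho(\omega,\cdot)\rangle\ge(\eta h)^{-1}\qquad\mbox{for all }\omega\in S^2 .
\end{equation}
The cell solutions, and hence $K$, are smooth. Let $P=|x|^\zeta Y$ be given by Lemma \ref{l:stable} for $h^{-1}K$, and put
$$\beta=-\re\zeta\in J,\qquad U=-K\nabla P .$$
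The field $U$ is nonzero, divergence-free and homogeneous of degree $\zeta-1$. Consequently $(\zeta+1)U=\curl(U\times x)$.

Fix $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$. Our density is
$$\rho_0(x)=\chi(2x)+\bigl(1-\chi(2x)\bigr)\,\varrho\bigl(x/|x|,x\bigr).$$
It has the properties stated in Theorem \ref{th:opt}. Let $\cR_\lambda$ be its resolvent.

\begin{lem}\label{l:data}
There exist $r>0$ and, for all large $R$, real divergence-free fields $a_R\in C_c^\infty(B_{2R})$ such that
$$\|\nabla^ka_R\|_\infty\le C_kR^{-1-\beta}\quad(k\ge0),\qquad\|\cR_\lambda(\rho_0a_R)\|_{L_2(B_r)}\ge\tfrac12 .$$
\end{lem}

\begin{proof}
\emph{Step 1: oscillating data can produce any mean flux.} We claim that, for all $U',G\in\C^3$, there are smooth functions $W,A,\pi$ of $(\omega,y)$, linear in $(U',G)$, such that
\begin{equation}\label{prof}
\lambda\varrho W-\Delta_yW+\nabla_y\pi+G=\varrho A,\qquad\dv_yW=\dv_yA=0,\qquad\langle W\rangle=U',\quad\langle A\rangle=0,
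\end{equation}
and such that $A(\omega,\cdot)=0$ whenever $U'=-K(\omega)G$.

Write $V_j=V_{e_j}$. The Gram matrix $B_{jk}=\langle\nabla_yV_j:\nabla_y\bar V_k\rangle$ is invertible. Otherwise $V_\xi$ would be constant for some $\xi\ne0$, and averaging \eqref{cell} would give $|K\xi|=|\xi|/\langle\varrho\rangle\le\eta h|\xi|$. But \eqref{real} gives $|K\xi|\ge(\epsilon_0-\eta)h|\xi|>\eta h|\xi|$.

For $c\in\C^3$ let $A=\sum_kc_k(\bar V_k-\langle\bar V_k\rangle)$. Let $W'$ solve \eqref{cell} with $\varrho A$ in place of $\xi$. Testing the equations for $V_j$ and $W'$ against each other, and then the equation for $V_j$ against $A$, we get
$$\langle W'\rangle\cdot e_j=\langle\varrho V_j\cdot A\rangle=-\lambda^{-1}\langle\nabla_yV_j:\nabla_yA\rangle=-\lambda^{-1}(Bc)_j .$$
So $c=-\lambda B^{-1}(U'+KG)$ and $W=W'-V_G$ satisfy \eqref{prof}.

\emph{Step 2: a two-scale approximate solution.} For $R>2$ put
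$$\chi_R(x)=\chi(x/R)-\chi(x),\qquad P_R=\chi_RP,\qquad U_R=(\zeta+1)^{-1}\curl(\chi_R\,U\times x).$$
Let $W_R(x,y)$, $A_R(x,y)$, $\pi_R(x,y)$ be given by Step 1 with $\omega=x/|x|$, $U'=U_R(x)$ and $G=\nabla P_R(x)$. These functions are supported in $\{1\le|x|<2R\}$, and their derivatives $\nabla_x^k\nabla_y^l$ are $O(|x|^{-1-\beta-k})$, uniformly in $R$. Moreover $A_R=0$ for $2\le|x|\le R$.

If a profile $F(x,y)$ obeys these bounds, and is divergence-free with mean zero in $y$, set
$$[F](x)=\curl\Bigl(\bigl(\curl_y(-\Delta_y)^{-1}F\bigr)(x,x)\Bigr).$$
This field is divergence-free, and $[F](x)-F(x,x)$ is $O(|x|^{-2-\beta})$ together with all its derivatives. Define
$$w_R=U_R+[W_R-U_R],\qquad\tilde a_R=\bigl[1_{\{|x|\ge R\}}A_R\bigr],\qquad\Pi_R=P_R+\pi_R(x,x).$$
These are smooth compactly supported functions, and $\|\nabla^k\tilde a_R\|_\infty\le C_kR^{-1-\beta}$. Each derivative in the slow variable gains a factor $|x|^{-1}$. So \eqref{prof} gives
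$$\lambda\rho_0w_R-\Delta w_R+\nabla\Pi_R=\rho_0\tilde a_R+f_R,\qquad\dv w_R=0,\qquad|f_R|\le C(1+|x|)^{-2-\beta}.$$
Here the part of $A_R$ supported in $\{1\le|x|\le2\}$ has been included in $f_R$. The errors $f_R$ are bounded in $L_2$. Hence, by \eqref{LM},
\begin{equation}\label{close}
\|w_R-\cR_\lambda(\rho_0\tilde a_R)\|_{L_2}\le C_1 .
\end{equation}

\emph{Step 3: the lower bound.} On $B_R$, the field $w_R$ agrees with a smooth field $w$ that does not depend on $R$. For $|x|\ge2$ it has the form $w=U+\curl\Psi$, with $\Psi=O(|x|^{-1-\beta})$. Choose $\varphi\in C_c^\infty(\R^3\setminus\{0\})$ with $\int U\cdot\varphi\ne0$. By homogeneity, for large $L$,
$$\Bigl|\int w(x)\cdot\varphi(x/L)\,dx\Bigr|\ge cL^{2-\beta}-CL^{1-\beta}.$$
Since $2-\beta>3/2$, it follows that $w\notin L_2$. Fix $r$ with $\|w\|_{L_2(B_r)}\ge C_1+1$. By \eqref{close}, $\|\cR_\lambda(\rho_0\tilde a_R)\|_{L_2(B_r)}\ge1$ for all large $R$. We take for $a_R$ either the real or the imaginary part of $\tilde a_R$.
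\end{proof}

\subsection{The nonlinear problem}

Let $u_0=\ep_Ra_R$, where $\ep_R=c_3R^{-2(s-\beta)}$ and $c_3\in(0,1)$ will be fixed below. By Lemma \ref{l:data},
$$\|u_0\|_\cX+\|u_0\|_\cM\le C\|u_0\|_{W^1_{p_*}}\le C\ep_RR^{s-\beta}=:\Lambda_R,\qquad\|u_0\|_{W^k_p}\le C_kR^{3/p-1-\beta}.$$
Both bounds tend to zero as $R\to\infty$, because $\beta\in J$. So for large $R$, Theorem \ref{th:exist} gives a global solution $(\rho,u)$. We have $\rho-\rho_0=\dv b$ with $b=-\int_0^t\rho u$. By \eqref{main},
$$t^{-\frac12}\|b\|_\infty+t^{\frac12}\|u\|_\infty+(1+t)^{-\frac s2}\|u\|_\cM+t^{\frac{1-s}2}\|\nabla u\|_\cM\le C\Lambda_R .$$
Since $\re\lambda>0$, the Laplace transform $\hat u=\int_0^\infty e^{-\lambda t}u\,dt$ belongs to $\cV$. The momentum equation gives
$$\lambda\rho_0\hat u-\Delta\hat u+\nabla\Pi=\rho_0u_0-\int_0^\infty e^{-\lambda t}\bigl(\dv(\rho u\otimes u)+\lambda\,u\dv b\bigr)\,dt .$$
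By Theorem \ref{th:res},
$$\|\hat u-\ep_R\cR_\lambda(\rho_0a_R)\|_{L_2(B_r)}\le C\Lambda_R^2\le Cc_3\,\ep_R .$$
Fix $c_3$ so that $Cc_3\le1/4$. Then Lemma \ref{l:data} yields
$$\ep_R/4\le\|\hat u\|_{L_2(B_r)}\le C\sup_{t>0}\sqrt t\,\|u(t)\|_\infty .$$
Consequently
$$\|u_0\|_{W^k_p}^{-\alpha}\ \sup_{t>0}\sqrt t\,\|u(t)\|_\infty\ge C_k^{-1}R^{\alpha(\beta+1-3/p)-2(s-\beta)}.$$
The right-hand side tends to infinity, by the definition of $J$. \qed

\section{Appendix}

The first lemma supplies the smooth data used in Section \ref{s:exist}.

\begin{lem}\label{l:approx}
Let $a\in\cX$ be divergence-free. There are divergence-free fields $a^j\in W^\infty_2$ such that $\|a^j\|_\cX\le C\|a\|_\cX$ and $a^j\to a$ in $L_{2,loc}$.
\end{lem}

\begin{proof}
Assume that $\|a\|_\cX=1$. Let $\chi_j=\chi(\cdot/j)$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. We compare $e^{t\Delta}a$ with $e^{j^2\Delta}a$, using \eqref{N} and $\|1_{B_{2j}}\|_\cM=Cj^{1+s}$. This gives
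$$\|1_{B_{2j}}\,e^{t\Delta}a\|_\cM\le Cj^s\qquad\mbox{for }0\le t\le j^2 .$$
For $t\ge j^2$ it follows that $\|\nabla e^{t\Delta}(\chi_ja)\|_\cM\le Ct^{-1/2}j^s$. For $t\le j^2$, the splitting $\chi_ja=\chi_j(a-e^{t\Delta}a)+\chi_je^{t\Delta}a$ gives the bound $C(t^{(s-1)/2}+j^{s-1})$. So $\|\chi_ja\|_\cX\le C$.

Put $a^j=e^{\Delta/j}\PP(\chi_ja)$. This field lies in $W^\infty_2$ and is bounded in $\cX$. By \eqref{N}, $\|a^j-\PP(\chi_ja)\|_\cM\le Cj^{-s/2}$. Finally, on $B_{j/2}$,
$$|\PP(\chi_ja)-a|=|\nabla\Delta^{-1}(a\cdot\nabla\chi_j)|\le Cj^{-3}\|a\|_{L_1(B_{2j})}\le Cj^{-1}.\qedhere$$
\end{proof}

The second lemma constructs the periodic medium of Section \ref{s:opt}. It consists of pipes surrounded by a very heavy fluid. Viscosity dominates in thin pipes, and inertia dominates in wide ones.

\begin{lem}\label{l:pipes}
Let $|\lambda|=1$ and $\re\lambda>0$. Let $K_\pm$ be continuous fields of real symmetric positive definite matrices on $S^2$, and put $K_0=K_++\lambda^{-1}K_-$. For every $\eta>0$ there are $h>0$ and a smooth function $\varrho\ge1$ on $S^2\times\T^3$ satisfying \eqref{real}.
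\end{lem}

\begin{proof}
Diagonalize $K_\pm$ at finitely many points, move the eigenvectors slightly to rational directions, and use a partition of unity. Adding a small constant to the coefficients, we see that $K_\pm$ can be approximated uniformly by finite sums $\sum_k\alpha_k^\pm(\omega)\,n_k\otimes n_k$. Here the $n_k$ are unit vectors with rational directions, and the $\alpha_k^\pm$ are continuous and positive. So we may assume that $K_\pm$ have this form.

For each $k$ take two closed geodesics $\Gamma_k^\pm$ of $\T^3$ with direction $n_k$, and let $L_k$ be their length. After generic translations, all these curves are disjoint. Fix $r_0$ such that the closed tubes of radius $r_0$ around them are embedded and disjoint. For small $h$ and large $N$, define $\varrho_N(\omega,\cdot)$ as follows:
\begin{itemize}
\item it equals $1$ in the tube around $\Gamma_k^+$ of radius $r=\bigl(8h\alpha_k^+(\omega)/(\pi L_k)\bigr)^{1/4}$;
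\item it equals $d=\pi r_0^2L_k/(h\alpha_k^-(\omega))$ in the tube around $\Gamma_k^-$ of radius $r_0$;
\item it equals $N$ elsewhere.
\end{itemize}

\emph{The limit $N\to\infty$.} Fix $h$, and let $\omega_N\to\omega$. Testing \eqref{cell} by $\bar V_\xi$ shows that the cell solutions for $\varrho_N(\omega_N,\cdot)$ are bounded in $W^1_2$, and are $O(N^{-1/2})$ in $L_2$ outside the tubes. So any weak limit vanishes outside the tubes belonging to $\omega$. Using divergence-free test fields compactly supported in these tubes, we see that the limit solves \eqref{cell} in each of them, with Dirichlet boundary condition.

In a tube of direction $n_k$, radius $r$ and density $d$, this problem has a unique solution. The transverse part of $\xi$ is a gradient there. So the solution is $(\xi\cdot n_k)\,n_k\,\phi$, where $(\lambda d-\Delta)\phi=1$ on the cross-section and $\phi=0$ on its boundary. The tube thus contributes
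$$L_k\,r^4\,g(\lambda dr^2)\ n_k\otimes n_k$$
to the limiting permeability, where $g(z)$ is the integral of $(z-\Delta)^{-1}1$ for the Dirichlet Laplacian of the unit disc. The sum of these contributions is continuous in $\omega$, and the sequence $\omega_N$ was arbitrary. Hence $K[\varrho_N(\omega,\cdot)]$ converges to this sum uniformly on $S^2$.

\emph{The limit $h\to0$.} Poiseuille's formula gives $g(0)=\pi/8$. By the spectral theorem, $zg(z)\to\pi$ as $|z|\to\infty$ with $\re z>0$. So the tubes around $\Gamma_k^+$ and $\Gamma_k^-$ contribute, respectively,
$$h\,\alpha_k^+\,(1+o(1))\,n_k\otimes n_k\qquad\mbox{and}\qquad h\,\lambda^{-1}\alpha_k^-\,(1+o(1))\,n_k\otimes n_k,$$
uniformly in $\omega$. We fix $h$ small, and then $N$ large. Both inequalities of \eqref{real} then hold for $\varrho_N$, with $\eta/2$ in place of $\eta$.

\emph{Smoothing.} The map $\omega\mapsto\varrho_N(\omega,\cdot)$ is continuous into $L_2(\T^3)$. By mollification in $y$ and a partition of unity in $\omega$, it is a uniform limit in $L_2(\T^3)$ of smooth functions $\varrho\ge1$. For two densities $\varrho,\varrho'\ge1$ with cell solutions $V,V'$, we have
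$$\xi'\cdot\bigl(K[\varrho]-K[\varrho']\bigr)\xi=\lambda\,\bigl\langle(\varrho'-\varrho)\,V_\xi\cdot V'_{\xi'}\bigr\rangle .$$
The cell solutions are bounded in $W^1_2$, hence in $L_4$. So $K[\cdot]$ is Lipschitz for the $L_2$ norm, and a sufficiently close smooth approximation satisfies \eqref{real}.
\end{proof}

\end{document}
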